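\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}

\title{Discreteness of the Seidel representation and short Hamiltonian loops}
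\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Seidel representation of $\pi_1\Ham(M,\omega)$ has discrete image for every closed symplectic manifold. The image is finitely generated when the counts are integers, for instance when $M$ is strongly semipositive. The proof attaches a shift operator to an arbitrary Hamiltonian loop and derives from it a linear differential equation for the logarithm of the Seidel element. As an application we treat short loops with no rationality assumption on $\omega$. The positive spectral norms of loops are bounded away from zero. A loop whose Hofer length is below an explicit constant changes no spectral invariant, and its fibration over $S^2$ satisfies the nonsqueezing theorem.
\end{abstract}

\maketitle

\section{Introduction}

The fundamental group of the group $\Ham(M,\omega)$ of Hamiltonian diffeomorphisms has been computed for few manifolds. It nevertheless governs a basic step in Hofer geometry, the passage from the universal cover, where Floer theory lives, to $\Ham(M,\omega)$ itself. The main tool for studying it is Seidel's homomorphism to the units of quantum cohomology. In general these units form an uncountable group of infinite series, and it is not known which of them come from loops.

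We show that very few do. The statement is a quantum counterpart of the flux conjecture, proved by Ono \cite{Ono}, which says that the flux homomorphism has discrete image. The same method gives control of short loops. We begin by fixing notation.

\subsection{The Seidel representation and the length of loops}
Let $(M,\omega)$ be closed and connected, of dimension $2n>0$. Put $H=H^{\mathrm{ev}}(M;\C)$ and $m=\dim H$. Let $\Lambda$ be the field of series $\sum c_it^{a_i}$ with $c_i\in\C$ and real exponents $a_i\to+\infty$. It is algebraically closed, and complete for the valuation $\val$ given by the least exponent. The valuation of a vector or a matrix is the least valuation of its entries.

Let $QH=H\otimes\Lambda$, with the small quantum product $*$ in which a class $A$ has weight $t^{\omega(A)}$. By Gromov compactness there is a largest $\hbar\in(0,\infty]$ such that
\[
\val(x*y-x\cup y)\ge\hbar\qquad\text{for all }x,y\in H .
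\]
By the \emph{eigenvalues} of $x\in QH$ we mean those of the operator $x*$.

A loop $\gamma$ in $\Ham(M,\omega)$ is the clutching function of a Hamiltonian fibration $P_\gamma\to S^2$. Let $\iota\colon M\to P_\gamma$ be the inclusion of a fiber and $h\in H^2(P_\gamma)$ its Poincar\'e dual. Let $u$ be the coupling class, that is, the extension of $[\omega]$ with $u^{n+1}=0$. The Seidel element $S(\gamma)\in QH$ counts holomorphic sections:
\begin{equation}\label{eq.seidel}
\int_M S(\gamma)\cup x=\sum_{h(B)=1}\langle\iota_*x\rangle_B\;t^{u(B)}.
\end{equation}
Here the brackets are genus zero Gromov--Witten invariants of $P_\gamma$. This defines a homomorphism
\[
S\colon\pi_1\Ham(M,\omega)\to QH^\times ;
\]
see Seidel \cite{Seidel}, Lalonde--McDuff--Polterovich \cite{LMP} and McDuff \cite{Mfib}. We use the normalization of McDuff--Tolman \cite{MT}. We omit their degree variable, which loses nothing because $S(\gamma)$ is homogeneous.

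A symplectic form on $P_\gamma$ is \emph{compatible} if it extends the forms on the fibers and induces the natural orientation. Its class is $u+\alpha h$, and $\alpha$ is called its \emph{area}. Let $\ell^+(\gamma)$ be the infimum of these areas, and set
\[
\ell(\gamma)=\ell^+(\gamma)+\ell^+(\gamma^{-1}),\qquad
\|\gamma\|=-\val S(\gamma)-\val S(\gamma^{-1}).
\]
The number $\|\gamma\|$ is the spectral pseudo-norm of $\gamma$. We have $0\le\|\gamma\|\le\ell(\gamma)$, and $\ell(\gamma)$ is at most the Hofer length of any loop in the class $\gamma$. See \cite{Pbook}, \cite[\S1.3]{Mvar} and \cite[\S2]{Mmon}.

\subsection{The image of the Seidel representation}
We say that $M$ \emph{has integral counts} if, in a basis of $H^{\mathrm{ev}}(M;\Z)/\mathrm{torsion}$, the structure constants of $*$ and all Seidel elements are series with integer coefficients. This holds when $M$ is strongly semipositive, meaning that no spherical class $A$ has $\omega(A)>0$ and $2-n\le c_1(A)<0$. In that case the invariants are signed counts of regular curves \cite[Chapters 8 and 11]{MS}. All symplectic four-manifolds are strongly semipositive.

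\begin{theorem}\label{thm.main}
Let $(M,\omega)$ be a closed symplectic manifold.
\begin{enumerate}
\item The image of $S$ is discrete: there is a constant $E$ such that $\val(S(\gamma)-1)>E$ implies $S(\gamma)=1$.
\item If $M$ has integral counts, then the image of $S$ is finitely generated. Its rank is bounded in terms of $n$ and $m$.
\end{enumerate}
\end{theorem}

\begin{remark}
For monotone $M$ this is elementary. Up to powers of $t$, the Seidel elements then lie in a ring of finite rank over $\Z$, and Dirichlet's unit theorem applies. The difficulty in general is that Seidel elements are infinite series. This happens already for $S^2\times S^2$ with factors of unequal area \cite{MT}.
\end{remark}

Theorem \ref{thm.main} rests on a linear statement. Let $\cS_0$ be the group of those elements $t^aS(\gamma)$, $a\in\R$, whose eigenvalues all have valuation zero. Such an element has a logarithm $\Log$, defined in Section \ref{sec.log}.

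\begin{theorem}\label{thm.linear}
For every closed symplectic manifold, the complex vector space $\cV\subset QH$ spanned by $\Log\cS_0$ has dimension at most $2m^2$.
\end{theorem}

\subsection{Applications to short loops}
Lalonde and McDuff \cite{LM} observed that loops of small positive length obstruct the transfer of length estimates from the universal cover to $\Ham(M,\omega)$. Following \cite[\S1.4]{Mvar}, a pseudo-norm is said to \emph{have short loops} if $0$ is not isolated among its values on $\pi_1\Ham(M,\omega)$. For the spectral pseudo-norm this cannot happen when $\omega(\pi_2(M))$ is discrete, because $\|\gamma\|$ is a period. When the periods are dense there is no such reason.

\begin{theorem}\label{thm.gap}
For every closed symplectic manifold there is $\epsilon>0$ such that $\|\gamma\|<\epsilon$ implies $\|\gamma\|=0$.
\end{theorem}

For loops that are short in Hofer's sense we get more, with an explicit constant. We call $M$ \emph{evenly Lefschetz} if $\omega^{n-2k}\colon H^{2k}(M;\R)\to H^{2n-2k}(M;\R)$ is an isomorphism whenever $2k\le n$. K\"ahler manifolds and all symplectic four-manifolds have this property.

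\begin{theorem}\label{thm.short}
Let $(M,\omega)$ be a closed symplectic manifold, and suppose that
\begin{equation}\label{eq.short}
\ell(\gamma)<\frac{\hbar}{(n+1)(2n+1)} .
\end{equation}
Then $S(\gamma)$, $S(\gamma^{-1})$ and the $H^0$--component of $S(\gamma)$ all have valuation zero. If $M$ is evenly Lefschetz, then $S(\gamma)=c\cdot1$ for some $c\in\Q^\times$.
\end{theorem}

\begin{corollary}\label{cor.short}
Suppose that $\gamma$ satisfies \eqref{eq.short}.
\begin{enumerate}
\item Composition with $\gamma$ changes no spectral invariant of any element of the universal cover of $\Ham(M,\omega)$.
\item The nonsqueezing theorem holds for $P_\gamma$: if a ball of radius $r$ embeds symplectically in $P_\gamma$, equipped with a compatible form of area $\alpha$, then $\pi r^2\le\alpha$.
\end{enumerate}
\end{corollary}

McDuff \cite[\S1.4]{Mvar} singled out nonsqueezing for all sufficiently short loops as the property needed to pass from the universal cover to $\Ham(M,\omega)$. She proved it for spherically rational manifolds, and obtained only a weighted version in general. Corollary \ref{cor.short}(2) removes the rationality assumption. Conditions under which \emph{all} loops preserve the spectral invariants are studied in \cite{Mmon}.

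\begin{remark}[Method]
A Hamiltonian circle action has a shift operator, which lifts the Seidel element to equivariant quantum cohomology and commutes with the quantum connection. See Okounkov--Pandharipande \cite{OP}, Braverman--Maulik--Okounkov \cite{BMO} and Iritani \cite{Ishift}. For a circle action, $P_\gamma$ is a symplectic quotient of $M\times\C^2$. The Fourier transform picture of Teleman \cite{Tel} and Iritani \cite{Ifourier} then suggests that the shift operator is $Q^{-1}\theta^2$, where $Q$ is the Novikov variable of the base and $\theta$ is the quantum connection of $P_\gamma$ in that direction.

A general loop has no equivariant cohomology, but this formula still makes sense, and we take it as a definition. The logarithm of the resulting operator solves an inhomogeneous differential equation whose homogeneous part depends only on $M$. Associativity in $P_\gamma$ was used earlier by McDuff \cite{Mfib,Mmon} to constrain Seidel elements. Our use of a differential equation to obtain finiteness is in the spirit of Manin \cite{Manin}.
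\end{remark}

\subsection{Some questions}
Our arguments say nothing about the kernel of $S$. In particular they do not decide whether Hofer's pseudo-norm itself has short loops. Two further points are left open.

\begin{question}
Is the image of $S$ finitely generated without the assumption of integral counts?
\end{question}

\begin{question}
Does the last statement of Theorem \ref{thm.short} hold without the Lefschetz condition?
\end{question}

\section{Preliminaries and setup}

Let $\partial=t\,d/dt$. This is a derivation of $\Lambda$ with field of constants $\C$, and it acts on vectors and matrices entrywise. On the even cohomology of any space, let $\mu$ be multiplication by $k$ on $H^{2k}$. An endomorphism \emph{has degree $j$} if $\ad\mu$ multiplies it by $j$.

\subsection{Quantum cohomology of the fibration}\label{sec.facts}
Fix a loop $\gamma$ and a real number $a$, and write
\[
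P=P_\gamma,\qquad \Omega=u+ah,\qquad S=t^aS(\gamma).
\]
We use the small quantum product on $(H^{\mathrm{ev}}(P;\C)\otimes\Lambda)[[Q]]$, given by
\[
x*y=\sum_B t^{\Omega(B)}Q^{h(B)}(x*y)_B,\qquad \int_P(x*y)_B\cup y'=\langle x,y,y'\rangle_B .
\]
The following standard facts are all that we need about it.
\begin{itemize}
\item[(A)] The product is commutative and associative, with unit $1$ and $(x*y)_0=x\cup y$. For $D\in H^2(P)$ the operator $(D*)_B$ has degree $1-c_1(P)(B)$. If $B\ne0$, then $(D*)_B$ is $D(B)$ times an operator independent of $D$. These are among the Kontsevich--Manin axioms \cite{FO,Hirschi}.
\item[(B)] If a class $B\neq0$ has a nonzero invariant, then
\[
h(B)\ge0,\qquad u(B)\ge-\ell^+(\gamma)\,h(B),
\]
and $u(B)>0$ when $h(B)=0$. For fixed $h(B)$ and bounded $u(B)$ there are finitely many such classes. This holds because the compatible forms are deformation equivalent and the invariants can be computed with a fibered almost complex structure \cite{Mfib}.
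\item[(C)] Rationally, restriction $H^*(P)\to H^*(M)$ is onto, with kernel $hH^*(P)$. Setting $Q=0$ and restricting to the fiber is a ring homomorphism to $QH$ \cite[Theorem 1.1 and Proposition 1.6]{Mfib}.
\item[(D)] $S(\gamma)$ is invertible, with inverse $S(\gamma^{-1})$ \cite[Theorem 1.5]{Mfib}. By \eqref{eq.seidel} and the divisor axiom,
\[
h*h=Q\,S^\sharp+O(Q^2),\qquad S^\sharp|_M=S .
\]
\end{itemize}
When $n=2$ the manifold $P$ is semipositive, so no virtual techniques are needed.

Using (C), choose a degree-preserving linear lift $x\mapsto\tilde x$ of $H$ to $H^{\mathrm{ev}}(P;\C)$ with $\tilde1=1$ and $\widetilde{[\omega]}=\Omega$. Then $H^{\mathrm{ev}}(P;\C)=\tilde H\oplus h\tilde H$. Write $c_1=c_1(M)$, and let $c^v=c_1(P)-2h$ be the vertical Chern class. Define $K,K'\in\End_\Lambda(QH)$ by
\begin{equation}\label{eq.K}
\Omega*\tilde x\equiv\widetilde{\omega*x}+h\widetilde{Kx},\qquad
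c^v*\tilde x\equiv\widetilde{c_1*x}+h\widetilde{K'x}\pmod Q .
\end{equation}
Note that $K(1)=0$ and $K'(1)\in\C\cdot1$.

\subsection{Logarithms}\label{sec.log}
If $s\in\Lambda$ has valuation zero and constant term $c$, put
\[
\Log s=\sum_{r\ge1}\frac{(-1)^{r-1}}{r}\,(s/c-1)^r .
\]
Then $\val\Log s>0$ and $\partial\Log s=\partial s/s$.

Let $A$ be an operator on an $N$--dimensional $\Lambda$--vector space, with all eigenvalues of valuation zero. Choose $p\in\Lambda[\xi]$ such that, for each eigenvalue $s$,
\begin{equation}\label{eq.taylor}
p(\xi)\equiv\Log s+\sum_{r\ge1}\frac{(-1)^{r-1}}{r}\,(\xi/s-1)^r\pmod{(\xi-s)^{N+1}} .
\end{equation}
Define $\Log A=p(A)$. This does not depend on $p$, and it is compatible with passing to quotients. If $\val\lambda=0$ and the eigenvalues of $A/\lambda-1$ have positive valuation, then
\begin{equation}\label{eq.series}
\Log A=\Log\lambda+\sum_{r\ge1}\frac{(-1)^{r-1}}{r}\,(A/\lambda-1)^r .
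\end{equation}
For $S\in\cS_0$ we define $\Log S\in QH$ in the same way, using quantum powers. Its eigenvalues have positive valuation.

\begin{lemma}\label{lem.log}
Let $\zeta$ be a $\Lambda$--linear operator commuting with $A$.
\begin{enumerate}
\item If an additive operator $D$ commutes with $A$ and satisfies $[D,f]=\zeta\,\partial f$ for $f\in\Lambda$, then $D$ commutes with $\Log A$.
\item If a $\Lambda$--linear operator $D$ satisfies $[A,D]=\zeta A$, then $[\Log A,D]=\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\partial$ to power series in $\xi-s$ by $\partial\xi=0$. It annihilates the series in \eqref{eq.taylor}, while $\xi\,d/d\xi$ sends that series to $1$. Hence $\partial p$ and $\xi p'-1$ are divisible by $(\xi-s)^N$ for every eigenvalue $s$, so both vanish at $A$. In case (1) we have $[D,p(A)]=\zeta\,(\partial p)(A)=0$. In case (2) we have $[p(A),D]=\zeta Ap'(A)=\zeta$.
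\end{proof}

\section{The shift operator of a Hamiltonian loop}

\subsection{Definition and first properties}
Keep the notation of Section \ref{sec.facts}, and let
\[
\cM=(H^{\mathrm{ev}}(P;\C)\otimes\Lambda)[[z,Q]].
\]
Give the monomial $z^iQ^dh^b\tilde x$, where $b\in\{0,1\}$, the \emph{weight} $i+2d+b$. Let $F^k\subset\cM$ consist of the series whose terms have weight at least $k$. Each $\cM/F^k$ is finite dimensional over $\Lambda$, the module $\cM$ is their inverse limit, and $\cM/F^1=QH$.

The quantum connection of $P$ gives operators
\[
\theta=zQ\partial_Q+h*,\qquad \nabla=z\partial+\Omega*,\qquad
\cE_0=z^2\partial_z+z\mu-c_1(P)* .
\]
They preserve each $F^k$. By (A),
\begin{equation}\label{eq.flat}
[\nabla,\theta]=0,\qquad[\cE_0,\theta]=z\theta,\qquad[\theta,Q]=zQ ,
\end{equation}
and $\nabla$ and $\cE_0$ commute with $Q$. Put
\[
\cE=\cE_0+2\theta=z^2\partial_z+z\mu+2zQ\partial_Q-c^v* .
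\]
This operator is $\Lambda$--linear.

By (A), $h*$ agrees with $h\cup$ modulo $Q$. Hence $\theta F^k\subset F^{k+1}$ and $\theta^2\cM\subset Q\cM$.

\begin{definition}
The \emph{shift operator} of $\gamma$ is $\bS=Q^{-1}\theta^2\colon\cM\to\cM$.
\end{definition}

\begin{lemma}\label{lem.shift}
The operator $\bS$ is $\Lambda[[z]]$--linear and preserves each $F^k$. Moreover:
\begin{enumerate}
\item $[\bS,\theta]=z\bS$, and $\bS$ commutes with $\nabla$ and $\cE$.
\item $\bS$ acts on $\cM/F^1=QH$ as $S*$. Each of its eigenvalues on any $\cM/F^k$ is an eigenvalue of $S$. In particular $\bS$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\theta^2F^k\subset F^{k+2}\cap Q\cM=QF^k$, so $\bS$ preserves $F^k$. From \eqref{eq.flat} we get
\[
\bS\theta=(\theta+z)\bS,\qquad[\nabla,\bS]=0,\qquad[\cE_0,\bS]=2z\bS .
\]
This gives (1).

For (2), write $h*\tilde x=h\tilde x+Qy$. Then $h*(h\tilde x)=(h*h)*\tilde x-Q\,h*y$, and the last term lies in $F^3$. So (C) and (D) give
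\begin{equation}\label{eq.leading}
h*\tilde x\equiv h\tilde x\pmod{F^2},\qquad
h*(h\tilde x)\equiv Q\,\widetilde{S*x}\pmod{F^3}.
\end{equation}
Therefore $\bS\tilde x\equiv\widetilde{S*x}$ modulo $F^1$.

In the associated graded module of $\cM$, modulo $z$, \eqref{eq.leading} gives
\[
\theta^{2d}\tilde x=Q^d\,\widetilde{S^d*x},\qquad
\theta^{2d+1}\tilde x=Q^dh\,\widetilde{S^d*x}.
\]
Since $S$ is invertible, induction on $k$ shows that the classes $z^i\theta^j\tilde x$ with $i+j=k$ span $F^k/F^{k+1}$. On these classes
\[
\bS\,z^i\theta^j\tilde x=z^i(\theta+z)^j\,\widetilde{S*x}.
\]
Filtering by the power of $z$, we see that $\bS$ is block triangular, with each diagonal block induced by $S*$.
\end{proof}

\subsection{The differential equation}
Assume now that $S\in\cS_0$, and put $V=\Log S$. By Lemma \ref{lem.shift}(2), the logarithm of $\bS$ is defined on each $\cM/F^k$. In the limit we obtain a $\Lambda[[z]]$--linear operator $\bL=\Log\bS$ on $\cM$. Lemmas \ref{lem.log} and \ref{lem.shift} give
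\begin{equation}\label{eq.L}
[\bL,\theta]=z,\qquad[\bL,\nabla]=0,\qquad[\bL,\cE]=0 .
\end{equation}
Let $\rho\colon\cM\to QH[[z]]$ be the map which sets $Q=0$ and restricts to the fiber. Define $Y_j\in\End_\Lambda(QH)$ by
\[
\rho\,\bL\tilde x=\sum_{j\ge0}z^j\,Y_jx .
\]

\begin{proposition}\label{prop.ode}
We have $Y_0=V*$. For $j\ge1$,
\begin{align}
\partial Y_j+[\omega*,Y_{j+1}]&=0,\label{eq.t}\\
(j+\ad\mu)Y_j-[c_1*,Y_{j+1}]&=0.\label{eq.z}
\end{align}
For $j=0$ the corresponding equations are
\begin{equation}\label{eq.zero}
\partial Y_0+[\omega*,Y_1]=K,\qquad[\mu,Y_0]-[c_1*,Y_1]=-K' .
\end{equation}
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{lem.shift}(2). Put $\Pi=\rho\bL$. Since $\rho\theta=0$, \eqref{eq.L} gives $\Pi\theta=z\rho$, and so $\Pi\theta^2=0$. As $\bS$ is bijective, $Q\cM=Q\bS\cM=\theta^2\cM$. Thus $\Pi$ vanishes on $Q\cM$. It follows that
\[
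\Pi(h\tilde x)=\Pi(\theta\tilde x)=zx .
\]

Let $\nabla_M=z\partial+\omega*$ and $\cE_M=z^2\partial_z+z\mu-c_1*$. By (C) and \eqref{eq.L},
\[
\Pi\nabla=\nabla_M\Pi,\qquad \Pi\cE=\cE_M\Pi .
\]
By \eqref{eq.K}, for $x\in QH[[z]]$,
\[
\nabla\tilde x\equiv\widetilde{\nabla_Mx}+h\widetilde{Kx},\qquad
\cE\tilde x\equiv\widetilde{\cE_Mx}-h\widetilde{K'x}\pmod Q .
\]
Apply $\Pi$ and write $Y=\sum z^jY_j$. We find
\[
[\nabla_M,Y]=zK,\qquad[\cE_M,Y]=-zK' .
\]
The coefficients of $z^{j+1}$ are the stated equations.
\end{proof}

Applying the first equation of \eqref{eq.zero} to $1$ gives
\begin{equation}\label{eq.V}
\partial V=Y_1(\omega)-\omega*Y_1(1).
\end{equation}
The point is that the coefficients of \eqref{eq.t}, \eqref{eq.z} and \eqref{eq.V} depend on $M$ alone, and not on the loop.

\section{Finiteness of the Seidel representation}

\subsection{Proof of Theorem \ref{thm.linear}}
Let $\mathcal U$ be the $\Lambda$--vector space of sequences $(Y_j)_{j\ge1}$ in $\End_\Lambda(QH)$ which satisfy \eqref{eq.z}.

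\begin{lemma}\label{lem.U}
We have $\dim_\Lambda\mathcal U\le\frac32m^2$.
\end{lemma}

\begin{proof}
The eigenvalues of $\ad\mu$ lie in $[-n,n]$, so $j+\ad\mu$ is invertible for $j>n$. Hence $Y_N$ determines $Y_j$ for $n<j\le N$. Take $m^2+1$ elements of $\mathcal U$. The linear relations among their $N$--th terms form a nonzero vector space, which decreases with $N$ for $N>n$. Some nontrivial relation therefore holds for all $N>n$. So the tails $(Y_j)_{j>n}$ form a space of dimension at most $m^2$.

If a nonzero sequence has zero tail, its last nonzero term $Y_j$ has degree $-j$. The endomorphisms of negative degree span a space of dimension at most $m^2/2$, and the lemma follows.
\end{proof}

On the space of all sequences $(Y_j)_{j\ge1}$ define $(\hat\partial Y)_j=\partial Y_j+[\omega*,Y_{j+1}]$. This operator satisfies
\[
\hat\partial(fY)=(\partial f)Y+f\,\hat\partial Y\qquad(f\in\Lambda).
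\]
Elements of $\ker\hat\partial$ which are independent over $\C$ are independent over $\Lambda$. Indeed, take a shortest $\Lambda$--linear relation among them, with one coefficient equal to $1$. Applying $\hat\partial$ gives a shorter relation, so all the coefficients are constants. By Lemma \ref{lem.U}, the solutions of \eqref{eq.t} and \eqref{eq.z} thus form a complex vector space of dimension at most $\frac32m^2$.

Now consider the complex vector space of pairs $(V,(Y_j)_{j\ge1})$ satisfying \eqref{eq.t}, \eqref{eq.z} and \eqref{eq.V}. If all the $Y_j$ vanish, then $\partial V=0$, so $V\in H$. This space therefore has dimension at most $\frac32m^2+m$, which is at most $2m^2$ because $m\ge2$. By Proposition \ref{prop.ode}, its projection to the first factor contains $\Log\cS_0$. \qed

\subsection{Proof of Theorem \ref{thm.main}}
Vectors with distinct valuations are linearly independent over $\C$. So Theorem \ref{thm.linear} implies:
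\begin{equation}\label{eq.finite}
\text{$\val$ takes finitely many values on $\cV\setminus\{0\}$.}
\end{equation}
Let $E\ge0$ be an upper bound for these values. If $\val(S(\gamma)-1)>E$, then $S(\gamma)\in\cS_0$, and $\val\Log S(\gamma)>E$ by \eqref{eq.series}. Hence $\Log S(\gamma)=0$ and $S(\gamma)=1$. This proves (1).

For (2), let $\cS$ be the image of $S$. Let $\chi_i\colon QH\to\Lambda$ be the $\Lambda$--algebra homomorphisms. There are at most $m$ of them, and the eigenvalues of $x$ are the $\chi_i(x)$. We filter $\cS$ in three steps.

\medskip\noindent\emph{Step 1: valuations of eigenvalues.}
Write $[\omega]=\sum a_kD_k$, where the $D_k$ are $b_2(M)$ integral classes. The Wang homomorphism $H^2(M;\Z)\to H^1(M;\Z)$ of $P_\gamma$ vanishes, by (C) and because its target is torsion free. So each $D_k$ has an integral lift $D_k'$. The condition $u^{n+1}=0$ gives
\[
u=\sum a_kD'_k-\frac{\int_{P_\gamma}(\sum a_kD'_k)^{n+1}}{(n+1)\int_M\omega^n}\;h .
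\]
Let $G\subset\R$ be the group generated by the $a_k$ and by the monomials of degree $n+1$ in the $a_k$ divided by $(n+1)\int_M\omega^n$. It is finitely generated and independent of $\gamma$. All exponents in the matrix of $S(\gamma)*$ lie in $G$. By the Newton polygon of the characteristic polynomial, $\val\chi_i(S(\gamma))\in\frac1{m!}G$.

The homomorphisms $\val\circ\chi_i$ therefore have finitely generated image on $\cS$. Their common kernel is $\cS'=\cS\cap\cS_0$.

\medskip\noindent\emph{Step 2: constant terms of eigenvalues.}
Let $\mathcal B$ be the $\Q$--algebra spanned by $\cS'$. For $x\in\mathcal B$ we have $\val\chi_i(x)\ge0$. Let $\bar\chi_i(x)$ be the constant term of $\chi_i(x)$. Reducing the characteristic polynomial of $x*$ modulo positive powers of $t$ shows that $\bar\chi_i(x)$ is algebraic, of degree at most $m$ over $\Q$. The ring $\bar\chi_i(\mathcal B)$ is thus a field, and by the primitive element theorem it is a number field of degree at most $m$.

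For $x\in\cS'$ the reduced polynomial is monic with integer coefficients, and the same holds for $x^{-1}$. So $\bar\chi_i(x)$ is an algebraic unit, and Dirichlet's theorem shows that $\bar\chi_i(\cS')$ is finitely generated. Let $\cS''\subset\cS'$ be the common kernel of the $\bar\chi_i$.

\medskip\noindent\emph{Step 3: the remaining subgroup.}
On $\cS''$ the logarithm is the series \eqref{eq.series} with $\lambda=1$. It is an injective homomorphism into $\cV$, inverted by the quantum exponential. It remains to show that $\Log\cS''$ is discrete in the Euclidean topology of $\cV$.

Choose a basis $V_1,\dots,V_d$ of $\cV$ from $\Log\cS_0$. These elements commute, and their powers tend to zero. So each coefficient of $\exp(\sum\tau_kV_k)$, that is, the coefficient of a given power of $t$ times a given integral basis vector, is a polynomial in $\tau\in\C^d$. The linear part of the exponential is $\sum\tau_kV_k$. We can therefore choose $d$ coefficients which define a polynomial map $\C^d\to\C^d$ with invertible derivative at $0$. This map is injective near $0$, and it sends $\Log\cS''$ into $\Z^d$. Hence $0$ is isolated in $\Log\cS''$, and $\cS''$ is free abelian of rank at most $2d\le4m^2$.

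\medskip
The ranks in all three steps are bounded in terms of $n$ and $m$. \qed

\section{Short loops and Hofer geometry}

\subsection{Normalizing a short loop}
Fix $\epsilon>0$ with $(n+1)\epsilon\le\hbar$. Define a weighted valuation $w$ on $QH$ by $w(x)=\val x+k\epsilon$ for $x\in H^{2k}\otimes\Lambda$, taking the minimum over homogeneous components. Thus $\val\le w\le\val+n\epsilon$.

\begin{lemma}\label{lem.normal}
Suppose that $\|\gamma\|<\epsilon$. Let $a$ be the valuation of the $H^0$--component of $S(\gamma^{-1})$, and let $S=t^aS(\gamma)$. Then:
\begin{enumerate}
\item $S=\lambda(1+y)$, where $\lambda\in\Lambda$ has valuation zero and $y\in H^{>0}\otimes\Lambda$.
\item There is $\eta>0$ such that $w(y*x)\ge w(x)+\eta$ for all $x$.
\item $S\in\cS_0$, and $V=\Log S$ satisfies $\val V\ge-n\epsilon$ and $S=c\exp V$, where $c$ is the constant term of $\lambda$.
\item If $\val V\ge0$, then $\val S=\val S^{-1}=0$.
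\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda_0$ and $\lambda_0'$ be the $H^0$--components of $S(\gamma)$ and $S(\gamma^{-1})$. The $H^0$--component of $S(\gamma)*S(\gamma^{-1})=1$ is $\lambda_0\lambda_0'$ plus terms of valuation at least $\hbar-\|\gamma\|>0$. Hence $\val\lambda_0+\val\lambda_0'=0$, which gives (1).

Both $\val S$ and $\val S^{-1}$ are therefore at most $0$. Their sum exceeds $-\epsilon$, so $\val y>-\epsilon$. The classical part of $y*$ raises the degree by at least one. The quantum part gains at least $\hbar$ in valuation and lowers the degree by at most $n$. Either way $w$ increases by at least $\val y+\epsilon>0$, which gives (2).

By (2) the powers of $y$ tend to zero and have valuation at least $-n\epsilon$. Now (3) follows from \eqref{eq.series}. Finally, if $\val V\ge0$ then $S^{\pm1}=c^{\pm1}\exp(\pm V)$ have nonnegative valuation, which gives (4).
\end{proof}

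\subsection{Proof of Theorem \ref{thm.gap}}
By \eqref{eq.finite} we may take $\epsilon$ so small that no element of $\cV$ has valuation in $[-n\epsilon,0)$. If $\|\gamma\|<\epsilon$, then Lemma \ref{lem.normal}(3) forces $\val V\ge0$. Lemma \ref{lem.normal}(4) then gives $\|\gamma\|=0$. \qed

\subsection{Proof of Theorem \ref{thm.short}}
Choose $\epsilon>\ell(\gamma)$ such that $\delta=(n+1)\epsilon$ satisfies
\begin{equation}\label{eq.delta}
(2n+1)\delta<\hbar .
\end{equation}
Take $a$, $S$, $\lambda$ and $V$ as in Lemma \ref{lem.normal}. Put $\Omega=u+ah$, and let $Y_j$ be as in Proposition \ref{prop.ode}.

By (B), $a\ge\val S(\gamma^{-1})\ge-\ell^+(\gamma^{-1})$. Using (B) again, every class $B$ contributing to the quantum product of $P$ satisfies
\begin{equation}\label{eq.energy}
\Omega(B)\ge-\epsilon\,h(B).
\end{equation}
This controls multisections of every degree. It is where we use the length of the loop rather than its spectral norm.

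\begin{lemma}\label{lem.growth}
We have $\val Y_j\ge-\delta j-n\epsilon$ for all $j$.
\end{lemma}

\begin{proof}
Extend $w$ to the terms of $\cM$ by
\[
w(z^iQ^dh^b\tilde x)=w(x)+\delta(i+2d+b),\qquad x\in QH .
\]
Let $\cM_0$ consist of the series all of whose terms have $w\ge0$. We claim that $\theta$ increases $w$ by at least $\delta$.

This is clear for $zQ\partial_Q$ and for $h\cup$. Consider a component of the $Q^d$--term of $h*$, with $d\ge1$, which raises the weight by $e$. Then $e\ge2d-1$.

If $e=1$, the component is $h\tilde x\mapsto Q\,\widetilde{S*x}$, by \eqref{eq.leading}. The claim holds for it because $S*$ does not decrease $w$, by Lemma \ref{lem.normal}(2).

If $e\ge2$, then $d\le e-1$. By \eqref{eq.energy} the component increases $w$ by at least
\[
e\delta-(e-1)\epsilon-n\epsilon=\delta+(e-2)n\epsilon\ge\delta .
\]
This proves the claim.

It follows that $\bS=Q^{-1}\theta^2$ preserves $\cM_0$. The eigenvalues of $\bS/\lambda-1$ on each $\cM/F^k$ are eigenvalues of $y$, so they have positive valuation. Thus $\bL$ is given there by the series \eqref{eq.series}, and it preserves $\cM_0$ as well. Since $\tilde H\subset\cM_0$, the estimate follows.
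\end{proof}

Write $Y_j=\sum_r t^rY_{j,r}$ with $Y_{j,r}\in\End(H)$.

\begin{lemma}\label{lem.chain}
Suppose that $Y_{j,r}\ne0$, where $j\ge1$ and $r\ne0$. Then $r\ge\hbar$, and $Y_{k,0}\ne0$ for some $k\ge2$.
\end{lemma}

\begin{proof}
Write $\omega*=(\omega\cup)+\sum_{s\ge\hbar}t^sC_s$, and let $\mathcal N=\ad(\omega\cup)$. The coefficient of $t^r$ in \eqref{eq.t} is
\begin{equation}\label{eq.coeff}
rY_{j,r}+\mathcal NY_{j+1,r}+\sum_{s\ge\hbar}[C_s,Y_{j+1,r-s}]=0 .
\end{equation}
Solve this for $Y_{j,r}$ and iterate $2n+1$ times. Since $\mathcal N^{2n+1}=0$, we find that $Y_{j',r'}\ne0$ for some $j'$ and $r'$ with
\[
j<j'\le j+2n+1,\qquad r'\le r-\hbar .
\]
We may repeat this step as long as the exponent is nonzero. After $N$ steps, Lemma \ref{lem.growth} gives
\[
r-N\hbar\ge-\delta\bigl(j+N(2n+1)\bigr)-n\epsilon ,
\]
which fails for large $N$ by \eqref{eq.delta}. So the process reaches the exponent $0$, after at least one step. Both assertions follow.
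\end{proof}

In particular $\val Y_j\ge0$ for all $j\ge1$. By \eqref{eq.V} we get $\val\partial V\ge0$, and hence $\val V\ge0$. Lemma \ref{lem.normal}(4) gives $\val S=\val S^{-1}=0$.

Next we show that $a=0$. Let $K_0$ be the constant term of $K$. By \eqref{eq.K} and (B),
\[
\Omega\cup\tilde x=\widetilde{\omega\cup x}+h\widetilde{K_0x}\qquad(x\in H).
\]
A derivative has no constant term, so \eqref{eq.zero} gives $K_0=[\omega\cup,Y_{1,0}]$. Therefore
\[
\sum_{i=0}^n\omega^i\cup K_0(\omega^{n-i})=[\omega^{n+1}\cup,\,Y_{1,0}](1)=0 .
\]
The cup power $\Omega^{n+1}$ is $h$ times the lift of this sum, so it vanishes. Thus $\Omega=u$, that is, $a=0$ and $S=S(\gamma)$. This proves the first statement of the theorem.

Suppose now that $M$ is evenly Lefschetz. Then $H$ is a representation of $\mathfrak{sl}_2$, with raising operator $\omega\cup$ and Cartan element $2\mu-n$. So the kernel of $\mathcal N$ on $\End(H)$ lies in nonnegative degrees. Equation \eqref{eq.coeff} with $r=0$ shows that $\mathcal NY_{k,0}=0$ for $k\ge2$. Hence these $Y_{k,0}$ have only components of degree at least $0$.

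The constant term of \eqref{eq.z} is
\[
(k+\ad\mu)Y_{k,0}=[c_1\cup,Y_{k+1,0}].
\]
If all $Y_{k,0}$ with $k\ge2$ lie in degrees at least $i\ge0$, this equation shows that they lie in degrees at least $i+1$. By induction they vanish. Lemma \ref{lem.chain} then implies that $Y_k=0$ for $k\ge2$ and that $Y_1$ is constant. By \eqref{eq.z}, $Y_1$ has degree $-1$. Thus $Y_1(1)=0$, and $Y_1(\omega)$ and $Y_1(c_1)$ lie in $\C\cdot1$.

Now \eqref{eq.V} says that $\partial V$ is constant. So $\partial V=0$ and $V\in H$. The second equation of \eqref{eq.zero}, applied to $1$, gives
\[
\mu V=-Y_1(c_1)-K'(1)\in\C\cdot1 ,
\]
and hence $V\in\C\cdot1$. The eigenvalues of $V$ have positive valuation, so $V=0$. By Lemma \ref{lem.normal}(3), $S(\gamma)=c\cdot1$. The constant $c$ is rational because Gromov--Witten invariants are. \qed

\subsection{Proof of Corollary \ref{cor.short}}
The spectral invariants satisfy the following relations \cite[\S2]{Mmon}:
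\begin{gather*}
c(x,\tilde\phi\gamma)=c(S(\gamma)*x,\tilde\phi),\qquad c(x,\mathrm{id})=-\val x,\\
c(x*y,\tilde\phi\tilde\psi)\le c(x,\tilde\phi)+c(y,\tilde\psi).
\end{gather*}
Since $\val S(\gamma)=0$, they give $c(x,\tilde\phi\gamma)\le c(x,\tilde\phi)$. The same argument for $\gamma^{-1}$ gives the opposite inequality. This proves (1).

By \eqref{eq.seidel}, the $H^0$--component of $S(\gamma)$ is $\sum_{h(B)=1}\langle\mathrm{pt}\rangle_B\,t^{u(B)}$. It has valuation zero, so $\langle\mathrm{pt}\rangle_B\neq0$ for some section class $B$ with $u(B)=0$. A compatible form of area $\alpha$ takes the value $\alpha$ on $B$. Choose a tame almost complex structure which is standard on a slightly smaller concentric ball. A stable holomorphic curve in the class $B$ passes through its center, and the monotonicity estimate gives $\pi r^2\le\alpha$, as in \cite[\S3.4]{Mfib}. This proves (2). \qed

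\end{document}
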